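\documentclass[11pt,a4paper]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,microtype}
\usepackage{thmtools,thm-restate}
\usepackage{hyperref}

\declaretheorem{theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{conj}{Conjecture}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\D}{\mathbb D}
\newcommand{\T}{\mathbb T}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\inte}{int}

\title[Polar $L_p$-Rogers--Shephard inequalities]{Polar $L_p$-Rogers--Shephard inequalities and Makai's conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove Makai's conjecture that $|K|\,|(K-K)^\circ|\ge (n+1)/n!$ for every convex body $K\subset\R^n$, and we show that simplices are the only minimizers. We then find the minimum of $|K|\,|(K\oplus_p-K)^\circ|$ for every $p\in[1,\infty]$, both among all convex bodies containing the origin and among those with a center of symmetry. As applications, we obtain in every dimension the least density of a non-separable lattice of convex bodies and the dual Minkowski theorem conjectured by \'Alvarez Paiva, Balacheff and Tzanev, together with their equality cases. These results follow from a sharp inequality for convex cones: the Holmes--Thompson volume of a ball of any given radius in the Thompson metric is smallest for the orthant. Its proof adapts the recent solution of the symmetric Mahler conjecture, which it contains as a limiting case.
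\end{abstract}

\maketitle

\section{Introduction}

\subsection{Rogers--Shephard inequalities and their polar form}
Let $K\subset\R^n$ be a convex body, that is, a compact convex set with interior points. We write $|K|$ for its volume and $h_K(u)=\max_{k\in K}\ip ku$ for its support function. Rogers and Shephard \cite{RS57,RS58} compared $K$ with two symmetric bodies built from it. They showed that
\begin{equation}\label{eq:RS1}
|K-K|\le\binom{2n}{n}|K|
\end{equation}
and that, whenever $0\in K$,
\begin{equation}\label{eq:RS2}
|\conv(K,-K)|\le 2^n|K|.
\end{equation}
The extremal bodies are exactly the simplices in \eqref{eq:RS1}, and exactly the simplices with a vertex at the origin in \eqref{eq:RS2}.

Firey summation joins these two constructions. For $0\in K$ and $1\le p\le\infty$, the body $K\oplus_p-K$ is defined by
\[
h_{K\oplus_p-K}(u)=\big\|\big(h_K(u),h_K(-u)\big)\big\|_p .
\]
It equals $K-K$ for $p=1$ and $\conv(K,-K)$ for $p=\infty$. Fradelizi, Manui, Meyer and Ndiaye \cite{FMMN} investigated how large this body can be within several classes of convex bodies. Kotrbat\'y and Mouamine \cite{KM} then found the maximum of $|K\oplus_p-K|/|K|$ over all bodies, and also over centrally symmetric ones.

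The size of a symmetric body $L$ can also be measured through its polar $L^\circ=\{u:h_L(u)\le1\}$. The Rogers--Shephard problem then asks for the least volume of $(K\oplus_p-K)^\circ$ when $|K|$ is given. This is the form needed in the geometry of numbers, since $(K-K)^\circ$ is the unit ball of the width function of $K$. The expected answer for $p=1$ goes back to Makai \cite{Makai}; see also \cite{MM}.

\begin{conj}[Makai]\label{conj:Makai}
Every convex body $K\subset\R^n$ satisfies
\[
|K|\,|(K-K)^\circ|\ge\frac{n+1}{n!}.
\]
\end{conj}

The planar case is a theorem of Eggleston \cite{Egg}. The symmetric Mahler inequality $|L|\,|L^\circ|\ge4^n/n!$ was recently proved in \cite{OAI-S}. Applied to $L=K-K$ and combined with \eqref{eq:RS1}, it gives a lower bound of order $\sqrt n/n!$, which misses the conjecture by a factor of order $\sqrt n$. Our first result settles the conjecture.

\begin{restatable}{theorem}{ThmMakai}\label{thm:Makai}
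For every convex body $K\subset\R^n$,
\[
|K|\,|(K-K)^\circ|\ge\frac{n+1}{n!},
\]
with equality if and only if $K$ is a simplex.
\end{restatable}

To treat the other values of $p$, put
\[
\kappa^\circ_{n,p}=\sum_{i=0}^n\binom ni\binom{n/p}{i/p}^{-1},
\qquad\text{where}\quad
\binom xy=\frac{\Gamma(x+1)}{\Gamma(y+1)\Gamma(x-y+1)}.
\]
Thus $\kappa^\circ_{n,1}=n+1$ and $\kappa^\circ_{n,\infty}=2^n$. The same sum, with $p$ replaced by its H\"older conjugate, is the constant for symmetric bodies in \cite[Conjecture 4]{FMMN}.

\begin{restatable}{theorem}{ThmLp}\label{thm:Lp}
Let $1<p\le\infty$. If a convex body $K\subset\R^n$ contains the origin, then
\[
|K|\,|(K\oplus_p-K)^\circ|\ge\frac{\kappa^\circ_{n,p}}{n!},
\]
with equality if and only if $K$ is a simplex with a vertex at the origin.
\end{restatable}

Central symmetry improves the constant exponentially.

\begin{restatable}{theorem}{ThmSym}\label{thm:sym}
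Let $1\le p\le\infty$. If a convex body $K\subset\R^n$ is symmetric about some point and contains the origin, then
\[
|K|\,|(K\oplus_p-K)^\circ|\ge\frac{2^n}{n!}\cdot\frac{\kappa^\circ_{n,p}-1}{n}.
\]
A cross-polytope with a vertex at the origin gives equality.
\end{restatable}

\subsection{Lattices}
The lattice width of $K$ is
\[
w(K)=\min\{h_{K-K}(u):u\in\Z^n\setminus\{0\}\}.
\]
It is the first of the successive minima $w_1\le\dots\le w_n$ of $(K-K)^\circ$ with respect to $\Z^n$. The arrangement $K+\Z^n$ is called non-separable if it meets every affine hyperplane, which forces $w(K)\ge1$. Makai \cite{Makai} conjectured that the density of such an arrangement is at least $(n+1)/(2^nn!)$.

\'Alvarez Paiva, Balacheff and Tzanev \cite{ABT} proposed a related dual of Minkowski's theorem: if $0$ is the only lattice point in the interior of a convex body $L$, then $|L^\circ|\ge(n+1)/n!$. This is the optimal isosystolic inequality for flat, not necessarily reversible, Finsler tori. Parts (ii) and (iii) below prove these two conjectures. We write
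\[
T_n=\conv(e_1,\dots,e_n,-e_1-\dots-e_n).
\]

\begin{restatable}{corollary}{CorLattice}\label{cor:lattice}
Let $K\subset\R^n$ be a convex body.
\begin{enumerate}
\item[(i)] We have $|K|\ge\frac{n+1}{2^nn!}\,w_1\cdots w_n$.
\item[(ii)] We have $|K|\ge\frac{n+1}{2^nn!}\,w(K)^n$, with equality if and only if $K$ is homothetic to $UT_n$ for some $U\in\mathrm{GL}_n(\Z)$.
\item[(iii)] If $K$ meets the hyperplane $\{k:\ip ku=1\}$ for every $u\in\Z^n\setminus\{0\}$, then $|K|\ge\frac{n+1}{n!}$, with equality if and only if $K=UT_n$ for some $U\in\mathrm{GL}_n(\Z)$.
\end{enumerate}
\end{restatable}

\subsection{Convex cones}
The difference body of a simplex does not minimize the volume product, which explains the loss of $\sqrt n$ above. We avoid this loss by working in dimension $m=n+1$, with the cone of affine functions that are nonnegative on $K$.

Let $C\subset\R^m$ be a proper cone, meaning a closed convex cone that has interior points and contains no line. For $x,y\in\inte C$ and $r>0$, set
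\[
B_y=(C-y)\cap(y-C),\qquad
\mathcal B(x,r)=(e^{-r}x+C)\cap(e^rx-C).
\]
Then $\mathcal B(x,r)$ is the ball of radius $r$ in the Thompson metric \cite{Tho}. This is a Finsler metric whose unit ball at $y$ is $B_y$, so its Holmes--Thompson volume is a constant multiple of $|B_y^\circ|\,dy$. We also use the characteristic function $\varphi_C(y)=\int_{C^*}e^{-\ip uy}\,du$, where $C^*$ is the dual cone.

\begin{restatable}{theorem}{ThmCone}\label{thm:cone}
Let $C\subset\R^m$ be a proper cone, where $m\ge2$. For all $x\in\inte C$ and $r>0$,
\[
\int_{\mathcal B(x,r)}\varphi_C(y)\,dy\;\ge\;\frac{m!}{2^m}\int_{\mathcal B(x,r)}|B_y^\circ|\,dy\;\ge\;(2r)^m .
\]
The three quantities coincide if and only if $C$ is a linear image of $\R^m_+$.
\end{restatable}

Letting $r\to0$ in the second inequality gives a mixed volume inequality, Proposition~\ref{prop:mixed}, which contains both Theorem~\ref{thm:Makai} and the symmetric Mahler inequality.

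Section~\ref{sec:pre} collects the classical facts that we use, and Section~\ref{sec:cone} proves Theorem~\ref{thm:cone}. Theorems~\ref{thm:Makai} and~\ref{thm:Lp} and Corollary~\ref{cor:lattice} are derived in Section~\ref{sec:polar}. Symmetric bodies are treated in Section~\ref{sec:sym}.

\subsection{Related literature}
The method of Section~\ref{sec:cone} comes from the proof of the symmetric Mahler inequality in \cite{OAI-S}. It combines a conformal map onto a lens, a mass estimate for high powers of holomorphic functions, and a packing by simplices. We use a different lens, adapted to the metric $dt/t$, and give all the details. Planar domains whose harmonic measure has a prescribed marginal were constructed by Gross \cite{Gross}.

A reader who wants only Theorems~\ref{thm:Makai}--\ref{thm:sym} may skip Section~\ref{sec:cone} and quote the result of \cite{OAI-S} in dimension $n+1$ at \eqref{eq:local}. The Cayley body used in that step already appears in \cite{RS58}, but to our knowledge the reduction of Conjecture~\ref{conj:Makai} is new. The passage from $p=1$ to general $p$ is a polar counterpart of an argument in \cite[Section 5]{KM}.

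For a problem analogous to Theorem~\ref{thm:cone} in Funk geometry, see \cite{FVW}. The planar inequalities in Corollary~\ref{cor:lattice} were proved in \cite{HX,FTM,ABT}. Upper bounds for the polars of difference bodies and their higher-order versions are given in \cite{HLLP}.

\section{Preliminaries}\label{sec:pre}
Our general reference is \cite{Sch}. We write $[N]=\{1,\dots,N\}$, and we extend $\ip{\cdot}{\cdot}$ bilinearly to $\C^m$. The open unit disc is $\D$, and its boundary is $\T$.

If $L\subset\R^n$ is an origin-symmetric convex body and $0<p<\infty$, polar coordinates give
\begin{equation}\label{eq:radial}
\int_{\R^n}\big(1-h_L(u)^p\big)_+\,du=\frac{p}{n+p}\,|L^\circ|.
\end{equation}
Minkowski's expansion in mixed volumes and the beta integral give
\begin{equation}\label{eq:Cayley}
\int_0^1|tK-(1-t)K|\,dt=\frac1{n+1}\sum_{i=0}^nV(K[i],-K[n-i]).
\end{equation}
We shall use Chebyshev's integral inequality: if two functions on an interval are monotone in the same direction, the mean of their product is at least the product of their means. When one of them is strictly monotone, equality forces the other to be constant on the open interval. We also need Minkowski's second theorem: the successive minima of $L$ with respect to $\Z^n$ have product at most $2^n/|L|$.

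For a proper cone $C\subset\R^m$, let $C^*=\{u:\ip uy\ge0\text{ for all }y\in C\}$. For $y\in\inte C$, the set
\[
P_y=\{u\in C^*:\ip uy\le1\}
\]
is a convex body, and $\varphi_C(y)=m!\,|P_y|$. A vector $v$ lies in $B_y$ exactly when $|\ip uv|\le\ip uy$ for all $u\in C^*$. Hence
\begin{equation}\label{eq:polarB}
B_y^\circ=\conv(P_y,-P_y).
\end{equation}
If $y\in\mathcal B(x,r)$, then $e^{-r}B_x\subset B_y\subset e^rB_x$. In particular, $y\mapsto|B_y^\circ|$ is continuous on $\inte C$. Finally,
\begin{equation}\label{eq:ball}
\mathcal B(x,r)=(\cosh r)\,x+(\sinh r)\,B_x .
\end{equation}

\section{Volumes of Thompson balls}\label{sec:cone}
Throughout this section, $r>0$ is fixed and $J=(e^{-r},e^r)$.

\subsection{A conformal map}

\begin{lemma}\label{lem:lens}
There are a real-analytic function $\lambda:J\to(0,\infty)$, tending to $0$ at both endpoints, and a biholomorphic map
\[
G:\D\to\Omega:=\{t+iv:\ t\in J,\ |v|<\lambda(t)\}
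\]
with the following properties. The map $G$ extends continuously to $\overline\D\setminus\{\pm1\}$. It carries the uniform probability measure on $\T$ to the measure given by $\frac{dt}{4rt}$ on each of the two arcs $\{t\pm i\lambda(t):t\in J\}$.
\end{lemma}

\begin{proof}
The function $g(s)=\exp\big(\frac{2r}\pi\arctan(\sinh s)\big)$ is an increasing real-analytic bijection from $\R$ onto $J$, and
\begin{equation}\label{eq:g}
\frac{g'(s)}{g(s)}=\frac{2r}{\pi\cosh s}.
\end{equation}
On the strip $S=\{s+i\eta:|\eta|<\pi/2\}$, define the holomorphic function
\[
\Psi(w)=\frac1\pi\int_\R\frac{g(s)}{\cosh(w-s)}\,ds=U(w)+iV(w).
\]
The probability density $\mathcal P_\eta(s)=\frac1\pi\operatorname{Re}\frac{1}{\cosh(s+i\eta)}$ is the Poisson kernel of $S$ for data that agree on the two boundary lines. Thus $U(\cdot+i\eta)=g*\mathcal P_\eta$, and $U$ extends continuously to $\overline S$ with $U(s\pm i\pi/2)=g(s)$.

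Since $g$ is real-analytic, Schwarz reflection applies locally to the functions $\Psi(w)-g(w\mp i\pi/2)$, whose real parts vanish on the respective boundary lines. Therefore $\Psi$ extends holomorphically across both lines.

We have $U_s=g'*\mathcal P_\eta>0$ in $S$, and $U_s=g'>0$ on $\partial S$. For each $|\eta|\le\pi/2$, the map $s\mapsto U(s+i\eta)$ is thus an increasing bijection from $\R$ onto $J$. Define $\lambda_\eta:J\to\R$ by
\[
\lambda_\eta\big(U(s+i\eta)\big)=V(s+i\eta).
\]
By the implicit function theorem, $\lambda_\eta(t)$ is real-analytic in $(t,\eta)$. The Cauchy--Riemann equations give
\[
\partial_\eta\lambda_\eta=V_\eta-\frac{V_sU_\eta}{U_s}=U_s+\frac{V_s^2}{U_s}>0 .
\]
As $\Psi$ is real on $\R$, we also have $\lambda_{-\eta}=-\lambda_\eta$. Put $\lambda=\lambda_{\pi/2}$. Then $\lambda>0$, the map $\Psi$ is a bijection from $S$ onto $\Omega$, and
\[
\Psi(s\pm i\pi/2)=g(s)\pm i\lambda(g(s)).
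\]
Moreover, $g'$ is bounded and tends to $0$ at infinity. By dominated convergence,
\[
\lambda(g(s))=\int_0^{\pi/2}(g'*\mathcal P_\eta)(s)\,d\eta\longrightarrow0\qquad\text{as }s\to\pm\infty .
\]

Now define $G(\tanh(w/2))=\Psi(w)$. The map $w\mapsto\tanh(w/2)$ sends $S$ onto $\D$, and it sends the two boundary lines onto the two arcs of $\T\setminus\{\pm1\}$. On these lines, the arc length $d\theta$ of $\T$ pulls back to $ds/\cosh s$. With $t=g(s)$, equation \eqref{eq:g} gives $\frac{d\theta}{2\pi}=\frac{dt}{4rt}$.
\end{proof}

We set $\lambda=0$ at the endpoints of $J$, so that $\overline\Omega=\{t+iv:t\in\overline J,\ |v|\le\lambda(t)\}$. Since $\lambda$ is analytic and not affine, $\lambda''$ does not vanish identically on any interval.

\subsection{A mass estimate}
The next lemma is a classical property of Lelong numbers \cite[Chapter III]{Dem}. We include its short proof.

\begin{lemma}\label{lem:mass}
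Let $f_1,\dots,f_N$ be holomorphic on an open set $\mathcal U\subset\C^m$. Suppose that they have exactly one common zero $z_0$, and that their differentials at $z_0$ span the dual of $\C^m$. Let $k\ge1$ be an integer and put $\tau=\sum_j|f_j|^{2k}$. If $\{\tau\le c\}$ is compact for every $c<1$, then
\[
\int_{\{\tau<1\}}\det\Big(\frac{\partial^2\tau}{\partial z_a\partial\bar z_b}\Big)\,dV\ge\frac{(k\pi)^m}{m!},
\]
where $dV$ is Lebesgue measure on $\C^m$.
\end{lemma}

\begin{proof}
Let $d^c=\frac i{4\pi}(\bar\partial-\partial)$, so that $(dd^c\tau)^m=\frac{m!}{\pi^m}\det(\partial^2\tau/\partial z_a\partial\bar z_b)\,dV$. Away from $z_0$, the function $\log\tau$ is smooth and plurisubharmonic. Hence the form
\[
\beta_\tau=d^c\log\tau\wedge(dd^c\log\tau)^{m-1}
\]
satisfies $d\beta_\tau\ge0$. Let $c\in(0,1)$ be a regular value of $\tau$. On the hypersurface $\{\tau=c\}$, we have $\beta_\tau=c^{-m}d^c\tau\wedge(dd^c\tau)^{m-1}$. Two applications of Stokes' theorem give, for small $\varepsilon>0$,
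\[
c^{-m}\int_{\{\tau<c\}}(dd^c\tau)^m=\int_{\{\tau=c\}}\beta_\tau\ge\int_{\{|z-z_0|=\varepsilon\}}\beta_\tau .
\]

As $\varepsilon\to0$, the function $\varepsilon^{-2k}\tau(z_0+\varepsilon z)$ converges locally uniformly, with all derivatives, to $\tau_0(z)=\sum_j|df_j(z_0)z|^{2k}$, which is positive for $z\ne0$. The last integral therefore tends to $\int_{\{|z|=1\}}\beta_{\tau_0}$.

Write $\log\tau_0=k\log|z|^2+\chi$, where $\chi$ is a smooth function on $\C P^{m-1}$. The form $d^c\log\tau_0$ has integral $k$ over each fiber of the Hopf map. Its differential is the pullback of $k\omega+dd^c\chi$, where $\omega$ is the Fubini--Study form normalized by $\int\omega^{m-1}=1$. Integrating along the fibers, we get
\[
\int_{\{|z|=1\}}\beta_{\tau_0}=k\int_{\C P^{m-1}}(k\omega+dd^c\chi)^{m-1}=k^m .
\]
It remains to let $c\to1$ through regular values.
\end{proof}

Now let $u_1,\dots,u_N$ be distinct vectors that span $\R^m$ and satisfy $\ip{u_j}x=1$ for a fixed $x\in\R^m$. Call $I\subset[N]$ a \emph{basis} if $u_I=(u_i)_{i\in I}$ is a basis of $\R^m$. For such an $I$ and for $\zeta\in(\overline\D\setminus\{\pm1\})^I$, let $z_I(\zeta)\in\C^m$ be the solution of
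\[
\ip{u_i}{z_I(\zeta)}=G(\zeta_i),\qquad i\in I .
\]
Let $\pi_I$ be the probability that a uniformly distributed $\zeta\in\T^I$ satisfies $\ip{u_j}{z_I(\zeta)}\in\overline\Omega$ for all $j\in[N]$.

\begin{lemma}\label{lem:bases}
We have $\sum_I\pi_I\ge1$, where the sum runs over all bases.
\end{lemma}

\begin{proof}
Put
\[
\mathcal U=\{z\in\C^m:\ip{u_j}z\in\Omega\text{ for all }j\},\qquad f_j(z)=G^{-1}(\ip{u_j}z).
\]
The only common zero of the $f_j$ is $z_0=G(0)\,x$, and $df_j(z_0)$ is a nonzero multiple of $u_j$. Fix $k$ and let $\tau=\sum_j|f_j|^{2k}$. On $\{\tau\le c\}$, with $c<1$, each $\ip{u_j}z$ stays in a compact subset of $\Omega$. Since the $u_j$ span $\R^m$, this sublevel set is compact. Lemma~\ref{lem:mass} and the Cauchy--Binet formula give
\[
\frac{(k\pi)^m}{m!}\le\sum_I\int_{\{\tau<1\}}\Big|\det\frac{\partial(f_i)_{i\in I}}{\partial z}\Big|^2\prod_{i\in I}k^2|f_i|^{2k-2}\,dV .
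\]

In the term indexed by $I$, use the coordinates $\zeta=(f_i(z))_{i\in I}$, whose inverse is $z_I$. Write $\zeta_i=\rho_i^{1/(2k)}\xi_i$ with $\rho_i>0$ and $\xi_i\in\T$. The area element of $\zeta_i$, multiplied by $k^2|\zeta_i|^{2k-2}$, equals $k\pi\,d\rho_i\,d\xi_i$, where $d\xi_i$ is the uniform probability measure on $\T$. On $\{\tau<1\}$, the vector $\rho$ lies in the simplex $\Delta=\{\rho_i>0,\ \sum_i\rho_i<1\}$. Hence
\[
1\le m!\sum_I\int_\Delta\int_{\T^I}\mathbf 1_{\mathcal U}\Big(z_I\big((\rho_i^{1/(2k)}\xi_i)_{i\in I}\big)\Big)\,d\xi\,d\rho .
\]
For almost every $(\rho,\xi)$, the argument of $\mathbf 1_{\mathcal U}$ tends to $z_I(\xi)$ as $k\to\infty$. The upper limit of the integrand is then at most $\mathbf 1_{\overline{\mathcal U}}(z_I(\xi))$. Since $|\Delta|=1/m!$, the reverse Fatou lemma finishes the proof.
\end{proof}

\subsection{Packing the dual balls}

\ThmCone*

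\begin{proof}
By \eqref{eq:polarB} and \eqref{eq:RS2}, we have $m!\,|B_y^\circ|\le2^m\varphi_C(y)$, which gives the first inequality. Equality there forces $P_y$ to be a simplex with a vertex at the origin for almost every $y$. In that case $C^*$, and therefore $C$, is a linear image of $\R^m_+$. Conversely, both integrals are linearly invariant. For $C=\R^m_+$ we have $\varphi_C(y)=(y_1\cdots y_m)^{-1}$, and all three quantities equal $(2r)^m$.

We turn to the second inequality. Choose a dense sequence of distinct points $u_1,u_2,\dots$ in $\{u\in C^*:\ip ux=1\}$. The sets
\[
\mathcal B_N=\{y\in\R^m:\ip{u_j}y\in\overline J\text{ for all }j\in[N]\}
\]
are compact for large $N$, and they decrease to $\mathcal B(x,r)\subset\inte C$. Fix $N$ so large that $\mathcal B_N$ is compact and contained in $\inte C$. By dominated convergence, it suffices to prove
\begin{equation}\label{eq:goal}
m!\int_{\mathcal B_N}|B_y^\circ|\,dy\ge(4r)^m .
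\end{equation}

For $y\in\inte\mathcal B_N$, write $t_j=\ip{u_j}y$ and consider the polytope
\[
Q_y=\{v\in\R^m:|\ip{u_j}v|\le\lambda(t_j)\text{ for all }j\in[N]\}.
\]
Given a basis $I$ and signs $\varepsilon\in\{-1,1\}^I$, define $v_{I,\varepsilon}(y)$ by $\ip{u_i}{v_{I,\varepsilon}(y)}=\varepsilon_i\lambda(t_i)$ for $i\in I$. Call $(I,\varepsilon)$ \emph{feasible at $y$} if $v_{I,\varepsilon}(y)\in Q_y$. By \eqref{eq:polarB}, the simplex
\[
\Sigma_{I,\varepsilon}(y)=\conv\big(\{0\}\cup\{\varepsilon_iu_i/t_i:i\in I\}\big)
\]
lies in $B_y^\circ$. Its volume is $|\det u_I|/(m!\prod_{i\in I}t_i)$.

If $G(\zeta_l)=t_l+i\varepsilon_l\lambda(t_l)$ for all $l\in I$, then $z_I(\zeta)=y+iv_{I,\varepsilon}(y)$. Up to a null set, the event defining $\pi_I$ therefore says that $y\in\inte\mathcal B_N$ and that $(I,\varepsilon)$ is feasible at $y$. Lemma~\ref{lem:lens} and the linear change of variables $y\mapsto(t_i)_{i\in I}$ give
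\[
\pi_I=\sum_\varepsilon\int_{\{y:\,(I,\varepsilon)\text{ feasible at }y\}}\frac{|\det u_I|}{\prod_{i\in I}4rt_i}\,dy .
\]
By Lemma~\ref{lem:bases},
\begin{equation}\label{eq:sum}
(4r)^m\le m!\int_{\mathcal B_N}\ \sum_{(I,\varepsilon)\text{ feasible at }y}|\Sigma_{I,\varepsilon}(y)|\,dy .
\end{equation}
Thus \eqref{eq:goal} follows once we show that, for almost every $y$, the simplices in \eqref{eq:sum} have disjoint interiors.

First fix $(I,\varepsilon)$ and $j\notin I$, and write $u_j=\sum_{i\in I}a_iu_i$. Pairing with $x$ gives $\sum_ia_i=1$. As $u_j$ differs from every $u_i$ with $i\in I$, at least two coefficients, say $a_i$ and $a_l$, are nonzero. In the coordinates $(t_s)_{s\in I}$, the two real-analytic functions
\[
\ip{u_j}{v_{I,\varepsilon}(y)}\pm\lambda(t_j)=\sum_{s\in I}a_s\varepsilon_s\lambda(t_s)\pm\lambda\Big(\sum_{s\in I}a_st_s\Big)
\]
have mixed derivative $\pm a_ia_l\lambda''(t_j)$ with respect to $t_i$ and $t_l$. So neither vanishes identically on the connected set $\inte\mathcal B_N$, and their zero sets are null. Discard these zero sets for all $I$, $\varepsilon$ and $j$.

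Now let $(I,\varepsilon)$ and $(I',\varepsilon')$ be feasible at one of the remaining points $y$, and suppose that the interiors of their simplices share a point $u$. Then $u$ is a combination of the vectors $\varepsilon_iu_i$, $i\in I$, with positive coefficients. Hence $v_{I,\varepsilon}(y)$ is the unique maximizer of $\ip u\cdot$ on $Q_y$. The same holds for $v_{I',\varepsilon'}(y)$, so the two points coincide. By the choice of $y$, the constraints of $Q_y$ that are active at this point are exactly those indexed by $I$. Therefore $I=I'$, and then $\varepsilon=\varepsilon'$ because $\lambda>0$ on $J$.
\end{proof}

\section{Polars of \texorpdfstring{$L_p$}{Lp}-difference bodies}\label{sec:polar}

\subsection{The case \texorpdfstring{$p=1$}{p=1}}

\begin{prop}\label{prop:mixed}
Every convex body $K\subset\R^n$ satisfies
\[
|(K-K)^\circ|\,\sum_{i=0}^nV(K[i],-K[n-i])\ge\frac{(n+1)2^n}{n!}.
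\]
\end{prop}

\begin{proof}
Let $C=\{(u,t)\in\R^{n+1}:h_K(-u)\le t\}$ and $x=(0,1)$. The dual cone $C^*$ is generated by $K\times\{1\}$. Divide the second inequality of Theorem~\ref{thm:cone} by $r^{n+1}$ and let $r\to0$. By \eqref{eq:ball} and the continuity of $y\mapsto|B_y^\circ|$, we obtain
\begin{equation}\label{eq:local}
|B_x|\,|B_x^\circ|\ge\frac{4^{n+1}}{(n+1)!}.
\end{equation}
Here $B_x=\{(u,t):h_K(-u)-1\le t\le1-h_K(u)\}$. Fubini's theorem and \eqref{eq:radial} give
\[
|B_x|=\int_{\R^n}\big(2-h_{K-K}(u)\big)_+\,du=\frac{2^{n+1}}{n+1}\,|(K-K)^\circ| .
\]
By \eqref{eq:polarB}, $B_x^\circ$ is the convex hull of $K\times\{1\}$ and $(-K)\times\{-1\}$. Its section at height $2t-1$ is $tK-(1-t)K$, so \eqref{eq:Cayley} yields
\begin{equation}\label{eq:Bpolar}
|B_x^\circ|=\frac2{n+1}\sum_{i=0}^nV(K[i],-K[n-i]).
\end{equation}
Inserting these two volumes into \eqref{eq:local} proves the claim.
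\end{proof}

\ThmMakai*

\begin{proof}
Keep the notation of the previous proof. The body $P_x$ is the pyramid with apex $0$ and base $K\times\{1\}$, so $|P_x|=|K|/(n+1)$. Apply \eqref{eq:RS2} to $P_x\subset\R^{n+1}$. By \eqref{eq:polarB} and \eqref{eq:Bpolar}, this gives
\[
\sum_{i=0}^nV(K[i],-K[n-i])\le2^n|K|,
\]
and equality forces $P_x$, hence $K$, to be a simplex. Together with Proposition~\ref{prop:mixed}, this proves the inequality and shows that only simplices can be extremal.

Conversely, the product $|K|\,|(K-K)^\circ|$ is affinely invariant, so it suffices to consider $K=\conv(0,e_1,\dots,e_n)$. Then $B_x$ is the parallelotope given by $|t|\le1$ and $|u_i+t|\le1$ for $i\in[n]$, and its volume is $2^{n+1}$. Hence $|(K-K)^\circ|=n+1$, while $|K|=1/n!$.
\end{proof}

\subsection{The case \texorpdfstring{$p>1$}{p>1}}
Assume that $0\in K$, and define
\[
F(t)=\big|\{u\in\R^n:h_K(-u)\le t,\ h_K(u)\le1-t\}\big|,\qquad 0\le t\le1 .
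\]
The sets in this formula all contain the origin. They are parallel sections of a convex body in $\R^{n+1}$ that is invariant under $(u,t)\mapsto(-u,1-t)$. Hence $F$ is upper semicontinuous and $F(t)=F(1-t)$. By the Brunn--Minkowski inequality $F^{1/n}$ is concave, so $F$ is nondecreasing on $[0,1/2]$.

For $1\le p<\infty$, put
\[
N_p(t)=\|(t,1-t)\|_p,\qquad
W_p(t)=(n+p)\,\frac{\big(t(1-t)\big)^{p-1}}{N_p(t)^{n+2p}}.
\]

\begin{lemma}\label{lem:slices}
For $1\le p<\infty$,
\[
|(K\oplus_p-K)^\circ|=\int_0^1W_p(t)F(t)\,dt
\qquad\text{and}\qquad
\int_0^1W_p(t)\,dt=\kappa^\circ_{n,p}.
\]
\end{lemma}

\begin{proof}
Since $h_K\ge0$, the set of $\theta\in[0,1]$ with $h_K(-u)^p\le\theta\le1-h_K(u)^p$ has length $(1-h_{K\oplus_p-K}(u)^p)_+$. By \eqref{eq:radial} and Fubini's theorem,
\[
|(K\oplus_p-K)^\circ|=\frac{n+p}p\int_0^1\big|\{u:h_K(-u)\le\theta^{1/p},\ h_K(u)\le(1-\theta)^{1/p}\}\big|\,d\theta .
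\]
Substitute
\begin{equation}\label{eq:subst}
\theta^{1/p}=\frac t{N_p(t)},\qquad
(1-\theta)^{1/p}=\frac{1-t}{N_p(t)},\qquad
d\theta=p\,\frac{\big(t(1-t)\big)^{p-1}}{N_p(t)^{2p}}\,dt .
\end{equation}
The volume under the integral becomes $N_p(t)^{-n}F(t)$, which gives the first identity. The same substitution shows that
\begin{align*}
\int_0^1W_p(t)\,dt&=\frac{n+p}p\int_0^1\big(\theta^{1/p}+(1-\theta)^{1/p}\big)^n\,d\theta\\
&=\sum_{i=0}^n\binom ni\frac{\Gamma(1+\frac ip)\,\Gamma(1+\frac{n-i}p)}{\Gamma(1+\frac np)}=\kappa^\circ_{n,p}.\qedhere
\end{align*}
\end{proof}

\ThmLp*

\begin{proof}
Since $W_1\equiv n+1$, Lemma~\ref{lem:slices} and Theorem~\ref{thm:Makai} give
\begin{equation}\label{eq:meanF}
\int_0^1F(t)\,dt=\frac{|(K-K)^\circ|}{n+1}\ge\frac1{n!\,|K|},
\end{equation}
with equality only for simplices.

For $1<p<\infty$, the function $W_p$ is symmetric about $1/2$. It is strictly increasing on $[0,1/2]$, because $t(1-t)$ increases and $N_p$ decreases there. Chebyshev's inequality and Lemma~\ref{lem:slices} yield
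\begin{equation}\label{eq:Cheb}
|(K\oplus_p-K)^\circ|\ge\kappa^\circ_{n,p}\int_0^1F(t)\,dt,
\end{equation}
with equality only if $F$ is constant on $(0,1)$. The same conclusion holds for $p=\infty$, since $|\conv(K,-K)^\circ|=2^nF(1/2)$. Combining \eqref{eq:meanF} and \eqref{eq:Cheb} proves the inequality.

If equality holds, then $K$ is a simplex and $F$ is a positive constant on $(0,1)$. Upper semicontinuity gives $F(0)>0$. Hence the normal cone $\{u:h_K(u)\le0\}$ of $K$ at the origin has interior points, so the origin is a vertex. Conversely, for $K=\conv(0,e_1,\dots,e_n)$ the set defining $F(t)$ is $[-t,1-t]^n$. Thus $F\equiv1$ and equality holds. Linear invariance covers all other simplices with a vertex at the origin.
\end{proof}

\subsection{Lattice width}

\CorLattice*

\begin{proof}
Minkowski's second theorem gives $w_1\cdots w_n\,|(K-K)^\circ|\le2^n$. With Theorem~\ref{thm:Makai}, this proves (i) and the inequality in (ii). Under the assumption of (iii), we have $h_K(\pm u)\ge1$ for all $u\in\Z^n\setminus\{0\}$. Thus $w(K)\ge2$, which gives the inequality in (iii).

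The simplex $T_n$ contains the origin and has volume $(n+1)/n!$. A nonzero $u\in\Z^n$ takes integer values at its vertices, and these values sum to zero without all vanishing. Hence $h_{T_n}(\pm u)\ge1$, with equality for $u=e_i$. So $T_n$ and its unimodular images are extremal in all three parts.

Suppose now that equality holds in (ii). The case $n=1$ is trivial, so let $n\ge2$, and rescale $K$ so that $w(K)=2$. The translates of $(K-K)^\circ$ by $\Z^n$ then have disjoint interiors, so $|(K-K)^\circ|\le1$. Since $|K|=(n+1)/n!$, Theorem~\ref{thm:Makai} shows that $K$ is a simplex and that $|(K-K)^\circ|=1$. These translates therefore tile $\R^n$.

Translate $K$ so that its vertices $a_0,\dots,a_n$ sum to zero. The map $Lu=(\ip{a_i}u)_{i=0}^n$ is an isomorphism onto $H=\{y\in\R^{n+1}:\sum_iy_i=0\}$. It sends $(K-K)^\circ$ to
\[
Z=\{y\in H:y_i-y_j\le1\text{ for all }i\ne j\}.
\]
The facets $Z_{ij}=Z\cap\{y_i-y_j=1\}$ satisfy $Z_{ij}=Z_{ji}+e_i-e_j$. Two of them meet in dimension $n-2$ only when they share their first or their second index. Hence every dihedral angle of $Z$ equals $2\pi/3$.

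Fix $i\neq j$. Some tile $Z+\gamma$, with $\gamma\in L\Z^n\setminus\{0\}$, meets $Z_{ij}$ in dimension $n-1$. Its facet $Z_{ji}+\gamma$ is then a translate of $Z_{ij}$ in the same hyperplane. Suppose that these two facets differ. Then an $(n-2)$-dimensional face $E$ of $Z+\gamma$ meets the relative interior of $Z_{ij}$. Choose a point of this intersection that lies on no facet hyperplane of a tile meeting $E$, except for hyperplanes containing $E$. Near this point, each tile containing it is a half-space or a dihedral wedge along $E$. The angles, each equal to $\pi$ or $2\pi/3$, must sum to $2\pi$. But $Z$ and $Z+\gamma$ already contribute $\pi+2\pi/3$, and the remaining $\pi/3$ cannot be filled. Hence $\gamma=e_i-e_j$.

We have shown that $L\Z^n\supset\Z^{n+1}\cap H$. The matrix $A$ with rows $a_1,\dots,a_n$ thus satisfies $A\Z^n\supset\Z^n$. Moreover, $|\det A|=n!\,|K|/(n+1)=1$. Consequently $A\in\mathrm{GL}_n(\Z)$ and $K=A^{\mathsf T}T_n$.

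Finally, equality in (iii) gives $K=UT_n+c$ by (ii). For each vector $u=(U^{\mathsf T})^{-1}e_i$, we have $1\le h_K(\pm u)=1\pm\ip cu$. Hence $c=0$.
\end{proof}

\section{Symmetric bodies}\label{sec:sym}
If $A\subset\R^n$ is an origin-symmetric convex body, every mixed volume in Proposition~\ref{prop:mixed} equals $|A|$. The proposition then reduces to the inequality of \cite{OAI-S},
\begin{equation}\label{eq:Mahler}
|A|\,|A^\circ|\ge\frac{4^n}{n!}.
\end{equation}
It remains to find the worst position of the origin.

\ThmSym*

\begin{proof}
Write $K=A+a$, where $A=-A$ and $a\in A$. For $|\xi|\le1$, put
\[
M(\xi)=\|(1+\xi,1-\xi)\|_p,\qquad
\psi(\xi)=\frac{M(\xi)-\xi M'(\xi)}{M(\xi)^{n+1}} .
\]
Then $h_{K\oplus_p-K}(u)=h_A(u)\,M\big(\ip au/h_A(u)\big)$. Differentiating $s^nM(s\xi)^{-n}$ with respect to $s$ shows that
\[
M(\xi)^{-n}=\int_0^1ns^{n-1}\psi(s\xi)\,ds .
\]
Integration in polar coordinates therefore gives
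\begin{equation}\label{eq:psi}
|(K\oplus_p-K)^\circ|=\int_{A^\circ}\psi(\ip au)\,du .
\end{equation}

The function $M$ is even and convex. On $[0,1]$, it follows that $M$ is nondecreasing and $M-\xi M'$ is nonincreasing. The latter is positive: it equals $1$ for $p=\infty$, and $M^{1-p}\big((1+\xi)^{p-1}+(1-\xi)^{p-1}\big)$ otherwise. Thus $\psi$ is even and nonincreasing on $[0,1]$.

If $a\ne0$ and $u$ is uniformly distributed in $A^\circ$, then $\ip au$ has an even density supported in $[-1,1]$. By the Brunn--Minkowski inequality, this density is nonincreasing on $[0,1]$. Chebyshev's inequality, \eqref{eq:psi} and \eqref{eq:Mahler} now give
\[
|K|\,|(K\oplus_p-K)^\circ|\ge|A|\,|A^\circ|\int_0^1\psi(\xi)\,d\xi\ge\frac{4^n}{n!}\int_0^1\psi(\xi)\,d\xi .
\]
This also holds for $a=0$, since $\psi$ is largest at $0$. Both steps are equalities for $A=\conv(\pm e_1,\dots,\pm e_n)$ and $a=e_1$.

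It remains to compute the integral. For $p=\infty$, it equals $\int_0^1(1+\xi)^{-n-1}d\xi=(2^n-1)/(n2^n)$. For $p<\infty$, set $\xi=2t-1$ and use symmetry and \eqref{eq:subst} to get
\begin{align*}
2^n\int_0^1\psi(\xi)\,d\xi&=\int_0^1\frac{t^{p-1}}{N_p(t)^{n+p}}\,dt\\
&=\frac1p\int_0^1(1-\theta)^{\frac1p-1}\big(\theta^{1/p}+(1-\theta)^{1/p}\big)^{n-1}d\theta\\
&=\sum_{i=0}^{n-1}\frac1{n-i}\binom{n-1}i\binom{n/p}{i/p}^{-1}
=\frac{\kappa^\circ_{n,p}-1}{n}.\qedhere
\end{align*}
\end{proof}

\begin{remark}
Our method compares $(K-K)^\circ$ with $K$, and not with a polar of $K$. We do not know whether every convex body satisfies
\[
|(K-K)^\circ|\ge\frac{n!}{(n+1)^n}\min_{z\in\inte K}|(K-z)^\circ|,
\]
which is an equality for simplices. Together with the Mahler inequality for general convex bodies \cite{OAI-G}, this would imply the inequality of Theorem~\ref{thm:Makai}.
\end{remark}

\end{document}
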